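# Minimax theory for entropy, volume and dimension in unknown manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Y_1,\dots,Y_n$ be i.i.d. with a density of smoothness $s$ on an unknown compact $m$-dimensional manifold of smoothness $\beta=\gamma+1\ge2$, where $s\le\beta$. We show that the minimax rate for estimating the Shannon or Rényi entropy is
$$n^{-1/2}+n^{-4s/(m+4s)}+n^{-4\gamma(m+2\gamma)/(m(m+4\gamma))},$$
up to a logarithmic factor in the last term. That term is the price of not knowing the manifold, and it is present even for uniform samples. Efficient estimation, with a central limit theorem centred at the true entropy, is possible if $s>m/4$ and $\gamma>(\sqrt5-1)m/8$. It is impossible if either inequality is reversed. We also find the minimax rate for the volume from a uniform sample when $m\ge4$, and the exact error exponent for the dimension. All the estimators use only interpoint distances.

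## 1. Introduction

High-dimensional data are often modelled as an i.i.d. sample from a density $\kappa$ on an unknown $m$-dimensional manifold $\mathcal M\subset\mathbb R^d$. Penrose and Yukich [18] asked what the interpoint distances reveal about the dimension of $\mathcal M$, its volume, and the entropy of $\kappa$. They proved laws of large numbers and central limit theorems for nearest neighbour estimators of these quantities, building on [9, 16]. Their central limit theorems are centred at the mean of the estimator. It therefore remained to determine how close to the truth an estimator can come, and when confidence intervals of length $n^{-1/2}$ exist.

Our goal is to answer these questions. On a known domain, the rate for smooth integral functionals of a density is $n^{-1/2}+n^{-4s/(m+4s)}$ [6, 7, 11, 15]. One might expect the same on an unknown manifold, since noiseless data locate the manifold very accurately. This is false in general. There is a third rate, of geometric origin.

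The following heuristic explains it. The typical spacing of the sample is $h=n^{-1/m}$, so the tangent planes are known to within $h^\gamma$. Wrinkles of wavelength $\ell\ll h$ can add a fraction $\ell^{2\gamma}$ to the volume, and so change the entropy by as much. They are visible only through the $n^2\ell^m$ pairs of points within distance $\ell$ of each other. Each such pair measures a squared slope with error $h^{2\gamma}$. Solving
$$\ell^{2\gamma}=h^{2\gamma}(n^2\ell^m)^{-1/2}$$
gives the third rate. We construct an estimator from these close pairs, and we show that no procedure does better.

Section 2 states the results for entropy, volume and dimension. Those for entropy rest on two general theorems in Section 3. Sections 4 and 5 contain geometric and analytic lemmas, and Sections 6 and 7 give the proofs.

The results are information-theoretic. The data are noiseless, the smoothness bounds are known, and no attempt is made to compute the estimators efficiently.

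## 2. Statistical functionals on manifolds

### 2.1. Terminology and definitions

For $a=k+\alpha$, with $k\in\mathbb Z^+$ and $0<\alpha\le1$, the norm $\|\cdot\|_{C^a}$ bounds the derivatives of order at most $k$ and the $\alpha$-Hölder constant of the $k$th derivative. We use operator norms, so that $\|\cdot\|_{C^a}$ is invariant under isometries. Fix
$$d\ge m+2,\qquad \beta\ge2,\qquad \gamma:=\beta-1,\qquad 0<s\le\beta,$$
and a constant $L$ that is large in terms of these parameters.

Let $\mathbb M_m$ be the class of compact $m$-dimensional submanifolds $\mathcal M\subset\mathbb R^d$, without boundary and of diameter at most $L$, with the following property. For each $y\in\mathcal M$ there is a map $g_y:T_y\mathcal M\to(T_y\mathcal M)^\perp$ with $\|g_y\|_{C^\beta}\le L$, such that $\mathcal M$ and $y+\operatorname{graph}(g_y)$ coincide in the open ball of radius $1/L$ about $y$.

Let $\mathbb P_m$ be the class of laws $\kappa(y)\,dy$ on some $\mathcal M\in\mathbb M_m$, where $dy$ is the volume element, $\kappa\ge1/L$ on $\mathcal M$, and $\kappa$ has an extension to $\mathbb R^d$ with $\|\kappa\|_{C^s}\le L$. The range $s\le\beta$ is the one in which smoothness of $\kappa$ does not depend on the choice of $C^\beta$ chart. Let $\mathbb U_m\subset\mathbb P_m$ consist of the uniform laws.

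The minimax risk of a functional $T$ over a class $\mathbb Q$ is
$$\mathcal R_n(T,\mathbb Q):=\inf_{\hat T}\sup_{P\in\mathbb Q}\big(\mathbb E|\hat T(Y_1,\dots,Y_n)-T(P)|^2\big)^{1/2}.$$
Put
$$a_n:=n^{-4s/(m+4s)},\qquad b_n:=n^{-2\gamma/m-2\gamma/(m+4\gamma)}=n^{-4\gamma(m+2\gamma)/(m(m+4\gamma))}.$$
The constants $c,C$, and those implied by $\lesssim$ and $O(\cdot)$, depend only on $m,d,\beta,s,L$ and the functional. Throughout, $n$ is large.

### 2.2. Estimators of intrinsic entropy

The Shannon entropy is $H_1:=-\int_{\mathcal M}\kappa\log\kappa$. The Rényi entropy of order $\rho$ is $(1-\rho)^{-1}\log I_\rho$, where $I_\rho:=\int_{\mathcal M}\kappa^\rho$.

**Theorem 2.1.** *Let $T=H_1$, or $T=I_\rho$ with $\rho\in\mathbb R\setminus\{0,1\}$. Then*
$$c\big(n^{-1/2}+a_n+b_n(\log n)^{-C}\big)\le\mathcal R_n(T,\mathbb P_m)\le C\big(n^{-1/2}+a_n+b_n(\log n)^{C}\big).$$

**Theorem 2.2.** *Let $T$ be as in Theorem 2.1. Put $\varsigma^2:=\operatorname{Var}[\log\kappa(Y_1)]$ for $H_1$, and $\varsigma^2:=\rho^2\operatorname{Var}[\kappa(Y_1)^{\rho-1}]$ for $I_\rho$. Suppose that*
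$$s>\frac m4\qquad\text{and}\qquad\gamma>\frac{\sqrt5-1}{8}\,m.\tag{2.1}$$
*Then there is an estimator $\hat T_n$ such that, for every $P\in\mathbb P_m$,*
$$n^{1/2}(\hat T_n-T)\xrightarrow{\mathcal D}\mathcal N(0,\varsigma^2),$$
*and $n\,\mathbb E(\hat T_n-T)^2\to\varsigma^2$ uniformly on $\mathbb P_m$. If either inequality in (2.1) is strictly reversed, then $n^{1/2}\mathcal R_n(T,\mathbb P_m)\to\infty$.*

**Remarks.** (i) (*The price of geometry.*) Take $\beta=s=2$. On a known manifold the rate is $n^{-1/2}+n^{-8/(m+8)}$. On an unknown manifold of dimension $m\ge7$ it is $n^{-4(m+2)/(m(m+4))}$, up to logarithms. The parametric rate is thus lost at $m=7$ rather than $m=9$, and for large $m$ the exponent is about halved.

(ii) (*Efficiency.*) The variance $\varsigma^2$ is the information bound even when $\mathcal M$ is known; see [5, 15]. The proof gives a consistent estimator of $\varsigma^2$, and hence confidence intervals. Both theorems pass to the Rényi entropy by taking logarithms.

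(iii) (*Relation to previous work.*) The limit theorems in [18] hold on $C^1$ manifolds and do not control the bias. Rates of normal approximation were obtained in [14]; see also [8]. Berrett, Samworth and Yuan [5] constructed efficient nearest neighbour estimators of entropy for densities on $\mathbb R^m$. On an unknown manifold, minimax rates are known for the manifold and its tangent spaces [1], for the density [4], and for the law in Wasserstein distance [10]. To our knowledge, none were known for entropy or volume.

Our treatment of the density follows the Taylor expansion method of [6, 11, 15]. Unusually close pairs of design points are also used for variance estimation in regression [19, 20].

### 2.3. Estimators of volume content

**Theorem 2.3.** *Let $T=\operatorname{vol}(\mathcal M)$. Then*
$$\mathcal R_n(T,\mathbb U_m)\le(\log n)^C\big(n^{-1/2-\beta/m}+b_n\big).$$
*If $m\ge4$ or $\beta\ge5/2$, then also*
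$$\mathcal R_n(T,\mathbb U_m)\ge(\log n)^{-C}\big(n^{-1/2-\beta/m}+b_n\big).$$

**Remarks.** (i) (*Relation to previous work.*) The volume estimator in [18] is shown there to be consistent, and its fluctuations are of order $n^{-1/2}$. Divol [10] estimates the volume measure at rate $(\log n/n)^{\beta/m}$. Theorem 2.3 shows that the total volume can be estimated at a polynomially faster rate. The term $n^{-1/2-\beta/m}$ is Bakhvalov's rate for randomized integration [3].

(ii) (*Range.*) In every dimension $m\ge4$, the rate is faster than $n^{-1/2}$ if $\gamma>(\sqrt5-1)m/8$, and slower if $\gamma<(\sqrt5-1)m/8$. We do not claim sharpness when both $m\le3$ and $\beta<5/2$. For non-uniform laws, Theorem 3.1 gives an upper bound for the volume.

### 2.4. Estimators of intrinsic dimension

**Theorem 2.4.** *Let $m<m'<d$. The minimax probability of error in deciding between $P\in\mathbb P_m$ and $P\in\mathbb P_{m'}$ is*
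$$\exp\Big(-\frac{\beta(m'-m)}{m}\,n\log n+O(n)\Big).$$

**Remark.** (*Relation to previous work.*) Consistency of particular dimension estimators is proved in [17, 18]. For manifolds of positive reach, which corresponds to $\beta=2$, Kim, Rinaldo and Wasserman [12] placed the coefficient of $-n\log n$ between $(m'-m)/m$ and $2(m'-m)$. Theorem 2.4 gives $2(m'-m)/m$. Its upper bound is a covering argument in the style of [2]. Since the error is so small, $m$ need not be known in Theorems 2.1–2.3.

## 3. General theorems

For $\varphi\in C^\infty(0,\infty)$ put
$$T_\varphi(P):=\int_{\mathcal M}\varphi(\kappa(y))\,dy,\qquad \psi(x):=\varphi(x)-x\varphi'(x).$$

**Theorem 3.1** (Linear expansion). *There is an estimator $\hat T_n$, depending only on the distances $\|Y_i-Y_k\|$, such that uniformly in $P\in\mathbb P_m$,*
$$\Big\|\hat T_n-T_\varphi-\frac1n\sum_{i=1}^n\big[\varphi'(\kappa(Y_i))-\mathbb E\varphi'(\kappa(Y_1))\big]\Big\|_{L^2}\lesssim(n\log n)^{-1/2}+a_n+b_n(\log n)^C.$$

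**Theorem 3.2** (Geometric lower bound). *If $m\ge4$ and $\psi$ has no zero, then $\mathcal R_n(T_\varphi,\mathbb U_m)\ge b_n(\log n)^{-C}$.*

## 4. Geometrical preliminaries

We may assume that $\mathcal M\subset B_L(0)$, by using one observation as the origin. If $\hat T$ is an estimator for that case, average $\hat T((O(Y_i-Y_1))_{i\ge2})$ over Haar-distributed orthogonal matrices $O$. The result depends only on interpoint distances, and by Jensen's inequality it satisfies the same $L^2$ bounds.

Fix a smooth even function $K$, supported in the unit ball of $\mathbb R^m$, with integral $1$ and vanishing moments of orders $1,\dots,N_0$, where $N_0>2\beta$. Put $K_\ell:=\ell^{-m}K(\cdot/\ell)$ and
$$n_0:=\lfloor n/\log n\rfloor,\qquad h:=(\log n)^{3/m}n^{-1/m},\qquad |F|_a:=\sup_x\|F(x+h\,\cdot)\|_{C^a(B_1)}.$$
Then $|FF'|_a\lesssim|F|_a|F'|_a$ and $\|F\|_{C^a}\lesssim h^{-a}|F|_a$.

Call an event *negligible* if its probability is at most $e^{-c\log^2n}$. Our estimators are truncated to a large fixed interval, and equal a constant if a required choice cannot be made. Negligible events can therefore be ignored.

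**The pilot manifold.** Since $n_0h^m\asymp\log^2n$, the first $n_0$ observations are $h$-dense in $\mathcal M$, outside a negligible event. Fix a countable Hausdorff-dense family in $\mathbb M_m$. Let $\mathcal M'$ be its first member that passes within $h^\beta$ of each of these observations and lies within $2h$ of their union.

Fix a small $\eta>0$ and a finite smooth partition of unity of $B_L(0)$ by functions $\chi$ whose supports have diameter at most $\eta$. Discard those supported farther than $\eta$ from $\mathcal M'$, since they vanish on $\mathcal M$. We treat the remaining $\chi$ one at a time.

Choose Cartesian coordinates centred at a point of $\mathcal M'$ within $\eta$ of the support of $\chi$, with $\mathbb R^m$ tangent to $\mathcal M'$. Both manifolds have bounded curvature and they are within $2h$ of each other. So near the origin they are graphs over $B_{8\eta}\subset\mathbb R^m$ of functions $g$ and $g'$ with bounded $C^\beta$ norms. Put
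$$\hat g:=K_h*g',\qquad X(\xi):=(\xi,\hat g(\xi)),\qquad \nu(\xi):=\begin{pmatrix}-D\hat g(\xi)^\top\\ I\end{pmatrix}.$$
The columns of $\nu$ span the normal space of the graph of $\hat g$. Let $\Pi(\xi)$ be the orthogonal projection onto that space.

As $\beta\ge2$, we have $\|\hat g\|_{C^\beta}\lesssim1$ and $|D\hat g|_a+|D^2\hat g|_a\lesssim1$ for each fixed $a$. Hence
$$\Psi(\xi,w):=X(\xi)+\nu(\xi)w,\qquad|\xi|\le6\eta,\quad|w|\le h,$$
is a diffeomorphism onto a tube. An observation in the tube has known coordinates $\xi,w$ and known displacement $N:=\nu(\xi)w$. Terms involving the coordinates of an observation outside the tube are read as zero.

**Lemma 4.1.** *The part of $\mathcal M$ in the tube is parametrized by $y(\xi)=X(\xi)+N(\xi)$, where $N=\nu\,w(\xi)$ and $|w|_\beta+|N|_\beta\lesssim h^\beta$. In particular $\|y\|_{C^\beta}\lesssim1$.*

*Proof.* On a ball of radius $Ch$, the function $g-g'$ is within $O(h^\beta)$ of its Taylor polynomial. It is also $O(h^\beta)$ on an $h$-dense subset. For $C$ large, Markov's inequality for polynomials then gives $|g-g'|_\beta\lesssim h^\beta$. The vanishing moments give $|g'-\hat g|_\beta\lesssim h^\beta$.

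Now magnify space by $1/h$ about a point of the graph of $\hat g$. The map $\Psi$ and its inverse then have bounded derivatives of each order, and $g-\hat g$ has $C^\beta$ norm $O(h^\gamma)$. So $\Psi^{-1}(x,g(x))$ differs from $\Psi^{-1}(x,\hat g(x))=(x,0)$ by $O(h^\gamma)$ in $C^\beta$. Inverting its first component shows that $w$ has $C^\beta$ norm $O(h^\gamma)$. Undoing the magnification gives the claim. $\square$

Let $G(\xi,w)$ be the Gram matrix of the columns of $(I-\Pi)\partial_\xi\Psi(\xi,w)$, and let $G^{ab}$ be the entries of its inverse. Put $j:=(\det G)^{1/2}$ and $\hat\jmath(\xi):=j(\xi,0)$. These are known functions of a point of the tube. We regard them as functions of $\xi$ by setting $w=w(\xi)$.

**Lemma 4.2.** *The volume element of $\mathcal M$ is $jW\,d\xi$, where*
$$W=1+e+O(h^{4\gamma}),\qquad e:=\tfrac12\sum_{a,b}G^{ab}\langle\Pi\partial_aN,\partial_bN\rangle.$$
*Moreover $|j/\hat\jmath-1|_\beta\lesssim h^\beta$ and $|e|_\gamma+|W-1|_\gamma\lesssim h^{2\gamma}$. The functions $j^{\pm1},G^{ab},\Pi,W,\partial_aN$ have bounded $C^\gamma$ norms, and $\|\partial_aN\|_\infty\lesssim h^\gamma$.*

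*Proof.* Since $(I-\Pi)\nu=0$ and $\Pi\,\partial X=0$,
$$(I-\Pi)\partial y=\partial X+(I-\Pi)(\partial\nu)w,\qquad \Pi\,\partial y=\Pi\,\partial N.$$
The metric is therefore $G+(\partial N)^\top\Pi\,\partial N$, and
$$W=\det\big(I+G^{-1}(\partial N)^\top\Pi\,\partial N\big)^{1/2}.$$
The bounds follow from $|(\partial\nu)w|_\beta\lesssim h^\beta$, $|\partial N|_\gamma\lesssim h^\gamma$ and $\|D\hat g\|_{C^\gamma}\lesssim1$. $\square$

Thus the coordinate $\xi(Y_1)$ has sub-probability density $p:=\kappa jW$. We put $f:=p/j=\kappa W$ and $D:=B_{3\eta}\subset\mathbb R^m$. The ball $D$ contains the supports of $\chi\circ y$ and $\chi\circ X$.

## 5. Bias and variance lemmas

We condition on the first $2n_0$ observations and form all averages from the remaining $n_1=n-2n_0$. The *$U$-statistic* of a kernel in $k$ arguments is its average over ordered $k$-tuples of distinct observations.

Call a function of $i\ge1$ observations *$(A,\ell)$-local* if it is bounded by $A\ell^{-m(i-1)}$ and vanishes unless their $\xi$-coordinates are within $C\ell$ of each other.

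**Lemma 5.1.** *Let a kernel in $k\le3$ arguments be a constant plus a bounded number of $(A,\ell)$-local functions of subsets of its arguments, where $\ell\le1$. Its $U$-statistic has variance*
$$\lesssim n^{-1}A_1^2+A^2\sum_{i=2}^kn^{-i}\ell^{-m(i-1)}.$$
*Here $A_1$ bounds the standard deviation of the conditional mean of the kernel given any one argument. One may always take $A_1\lesssim A$.*

*Proof.* By Hoeffding's decomposition, the variance is $\lesssim\sum_{i=1}^kn^{-i}V_i$, where $V_i$ is the largest variance of the conditional mean given $i$ arguments. Since $p$ is bounded, integrating out arguments of a local function leaves a $(CA,\ell)$-local function or a constant. A local function of $i$ arguments has second moment $\lesssim A^2\ell^{-m(i-1)}$. $\square$

Put $\sigma:=\min(s,\gamma)$. The next lemma says that the smoothing error in the integral of a product is of second order.

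**Lemma 5.2.** *Let $F_1,\dots,F_k\in C^\sigma(\mathbb R^m)$ be supported in a fixed ball, where $2\le k\le4$. Let $|\tau_i|\le1$ and $\Lambda(z):=\int\prod_iF_i(\xi+\tau_iz)\,d\xi$. Let $H$ be a fixed bounded function with compact support and vanishing moments of orders $1,\dots,N_0$. Then for $\ell\le1$,*
$$\Big|\int H(z)\big(\Lambda(\ell z)-\Lambda(0)\big)dz\Big|\lesssim B\ell^{2\sigma},$$
*where*
$$B:=\sum_{i\ne i'}\|F_i\|_{C^\sigma}\|F_{i'}\|_{C^\sigma}\prod_{i''\ne i,i'}\|F_{i''}\|_\infty.$$

*Proof.* Let $S_r$ be a smooth Fourier cutoff that keeps frequencies up to $2^r$ and removes those beyond $2^{r+1}$. Then $F_i-S_rF_i$ is $O(2^{-\sigma r}\|F_i\|_{C^\sigma})$ in both $L^1$ and $L^\infty$. Define $\Lambda_r$ like $\Lambda$, with $S_rF_i$ in place of $F_i$.

Telescope $\Lambda-\Lambda_r$. Each term integrates some $F_i-S_rF_i$ against a product of translates of the other factors, smoothed or not. The corresponding product of the $S_{r-4}F_{i'}$ has its spectrum in $\{|\omega|<2^r\}$, so subtracting it does not change the integral. Hence $\|\Lambda-\Lambda_r\|_\infty\lesssim B2^{-2\sigma r}$.

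The function $\Lambda_{r+1}-\Lambda_r$ has frequencies $O(2^r)$. By Bernstein's inequality and the vanishing moments, it contributes
$$\lesssim B2^{-2\sigma r}\min\big(1,(2^r\ell)^{N_0+1}\big).$$
Similarly $\Lambda_0$ contributes $O(B\ell^{N_0+1})$. Summing over $r\ge0$ completes the proof. $\square$

For points $y,y'$ of the tube with coordinates $\xi,\xi'$, define
$$\Theta_\ell(y,y'):=\frac1{4j(y')}\sum_{a,b}G^{ab}(y)\,\partial_a\partial_bK_\ell(\xi'-\xi)\,\big|\Pi(\xi)\big(N(y')-N(y)\big)\big|^2.$$
By Lemma 4.2, this kernel is $(Ch^{2\gamma},\ell)$-local on $\mathcal M$.

**Lemma 5.3.** *Let $u$ be a function of $\xi$, supported in $D$, with $\|u\|_{C^\sigma}\lesssim1$. For $\ell\le h$,*
$$\Big|\mathbb E\big[u(\xi(Y_1))\,\Theta_\ell(Y_1,Y_2)\big]-\int u\,p\,f\,e\,d\xi\Big|\lesssim\ell^{2\sigma}\big(\|u\|_\infty+h^\sigma\big).$$

*Proof.* Write $\xi'=\xi+\ell z$ and
$$N(\xi')-N(\xi)=\ell\int_0^1\partial N(\xi+\tau\ell z)z\,d\tau.$$
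The expectation is then a finite sum of averages over $\tau,\tau'\in[0,1]$ of integrals $\int H(z)\Lambda(\ell z)\,dz$. Here $H(z)=z_{a'}z_{b'}\partial_a\partial_bK(z)$, and the four factors of $\Lambda$ are:

- $upG^{ab}/4$ times an entry of $\Pi$, evaluated at $\xi$;
- $f$, evaluated at $\xi+\ell z$;
- components of $\partial_{a'}N$ and of $\partial_{b'}N$, evaluated at $\xi+\tau\ell z$ and $\xi+\tau'\ell z$.

We multiply the last three by a cutoff equal to one near $D$. Integration by parts shows that $H$ has the required vanishing moments, and that $\int H=\delta_{aa'}\delta_{bb'}+\delta_{ab'}\delta_{ba'}$. So the terms $\Lambda(0)\int H$ add up to $\int upfe$.

All four factors have bounded $C^\sigma$ norms, and the last two are $O(h^\sigma)$ uniformly. Lemma 5.2 gives the bound. $\square$

## 6. Proofs of Theorems 3.1 and 3.2

### 6.1. Proof of Theorem 3.1

It suffices to estimate $T_\chi:=\int\chi\varphi(\kappa)\,dy$ for each $\chi$. We have $\kappa=f/W$ and
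$$\varphi(f/W)W=\varphi(f)+\psi(f)e+O(h^{4\gamma}).$$
Put
$$q:=\chi p/\hat\jmath,\qquad v:=(q,f),\qquad F(q,f):=q\varphi(f)/f,\qquad \Omega(x):=\psi(x)/x^2.$$
Then
$$T_\chi=\int_D\hat\jmath\,F(v)\,d\xi+\int_D\chi\,\Omega(f)\,p\,f\,e\,d\xi+O(h^{4\gamma}).\tag{6.1}$$
We call the two integrals the density term and the slope term. Note that $h^{4\gamma}=o(b_n)$.

*Step 1: a pilot density.* By Lemmas 4.1 and 4.2, and since $s\le\beta$, the vector $v$ is uniformly within $O(h^{2\gamma})$ of $(\chi\kappa j/\hat\jmath,\kappa)$, which has bounded $C^s$ norm. Hence on $B_{5\eta}$,
$$\|v-K_\ell*v\|_\infty\lesssim\ell^s+h^{2\gamma}.\tag{6.2}$$
Put $\ell_1:=n^{-1/(m+2s)}$ and $\varepsilon:=\ell_1^s\log^2n$. Since $s\le\beta\le2\gamma$, both $h^\beta$ and $h^{2\gamma}$ are $o(\varepsilon)$.

Average $K_{\ell_1}(\xi-\xi(Y_i))/j(Y_i)$ over the second block of $n_0$ observations. By (6.2), Bernstein's inequality and a union bound over a fine grid, this average is uniformly within $\varepsilon/2$ of $\kappa\circ y$, outside a negligible event. We can therefore choose, from a countable dense family, a function $\hat f$ within $\varepsilon$ of it, with $1/L\le\hat f\le L$ and $\|\hat f\|_{C^s}\lesssim1$. Put
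$$\hat v:=\big((\chi\circ X)\hat f,\ \hat f\big),\qquad\delta:=v-\hat v.$$
Then $\|\delta\|_\infty\lesssim\varepsilon$.

*Step 2: the density term.* With $F_k:=D^kF(\hat v)/k!$, Taylor's formula gives
$$F(v)=F(\hat v)+F_1[\delta]+F_2[\delta,\delta]+F_3[\delta,\delta,\delta]+O(\varepsilon^4),$$
and $\varepsilon^4=o(a_n)$. Set
$$\ell_2:=n^{-2/(m+4s)},\qquad\ell_3:=\max\big(\ell_2,(\ell_2n^{-1/m})^{1/2}\big),\qquad\delta_k:=K_{\ell_k}*v-\hat v.$$
Then $\|\delta_k\|_\infty\lesssim\varepsilon$. Replace the quadratic and cubic terms by
$$2F_2[\delta,\delta_2]-F_2[\delta_2,\delta_2]\qquad\text{and}\qquad3F_3[\delta,\delta_3,\delta_3]-2F_3[\delta_3,\delta_3,\delta_3].\tag{6.3}$$
These are their first-order expansions about $\delta_2$ and $\delta_3$. By (6.2), the error is
$$\lesssim\ell_2^{2s}+\varepsilon\ell_3^{2s}+h^{4\gamma}.$$
Here $\ell_2^{2s}=a_n$. Also $\varepsilon\ell_3^{2s}\le a_n$, because $\varepsilon$ and $n^{-s/m}$ are both at most $a_n^{1/4}$.

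Attach to an observation $Y$ the mark $\mu(Y):=(\chi(Y)/\hat\jmath,\,1/j)$. For a bounded vector function $u$ supported in $D$,
$$\int u\cdot\delta=\mathbb E\big[u(\xi(Y))\cdot\mu(Y)\big]-\int u\cdot\hat v,\qquad\delta_k(\xi)=\mathbb E\big[K_{\ell_k}(\xi-\xi(Y))\mu(Y)\big]-\hat v(\xi).$$
Use a different observation for each factor. The integrals against $\hat\jmath$ of $F_1[\delta]$ and of the terms in (6.3) then become means of explicit kernels, and we estimate them by their $U$-statistics.

For $k=2,3$, Lemma 5.1 applies with $A\lesssim1$ and $\ell=\ell_k$. It also applies with $A_1\lesssim\varepsilon$, since every factor that is integrated out becomes $\delta$ or $\delta_k$. The variances are
$$\lesssim\varepsilon^2n^{-1}+n^{-2}\ell_2^{-m}+n^{-3}\ell_3^{-2m}\lesssim\varepsilon^2n^{-1}+a_n^2.$$
For $k=1$ the kernel is, up to an additive constant,
$$\hat\jmath\,F_1[\mu(Y)]=\chi(Y)\,\varphi'(\kappa(Y))+O(\varepsilon).\tag{6.4}$$

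*Step 3: the slope term.* Put
$$t:=n^{-1/(m+4\sigma)},\qquad r:=n^{-1/m}t,\qquad r':=n^{-1/m}t^{1/2}.$$
Then $h\le t$, $\varepsilon+h^\sigma\le t^\sigma$ and $nt^m=t^{-4\sigma}$. Replacing $\Omega(f)$ by $\Omega(\hat f)+\Omega'(\hat f)(f-\hat f)$ in (6.1) costs $O(\varepsilon^2h^{2\gamma})$. We estimate the two resulting integrals by the $U$-statistics of
$$\chi(y)\,\Omega(\hat f(\xi))\,\Theta_r(y,y')$$
and
$$\chi(y)\,\Omega'(\hat f(\xi))\,\Theta_{r'}(y,y')\Big(\frac{K_{r'}(\xi-\xi'')}{j(y'')}-\hat f(\xi)\Big).$$

By Lemma 5.3, the first has bias $O(r^{2\sigma})$.

For the second, integrate out $y''$ and apply Lemma 5.3 with $u=\chi\Omega'(\hat f)(K_{r'}*f-\hat f)$, which is $O(\varepsilon)$ uniformly. This gives an error $O((\varepsilon+h^\sigma)r'^{2\sigma})$. It remains to replace $K_{r'}*f$ by $f$. Apply Lemma 5.2 with $H=K$ to the two factors $f$ and $\chi\Omega'(\hat f)pfe$. The latter has $C^\sigma$ norm $O(h^\sigma)$, so the replacement costs $O(h^\sigma r'^{2\sigma})$.

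The total bias is therefore $O(h^{2\sigma}t^{2\sigma})$. By Lemma 5.1 with $A\lesssim h^{2\gamma}$, the variance is
$$\lesssim h^{4\gamma}\big(n^{-1}+n^{-2}r^{-m}+n^{-3}r'^{-2m}\big)\lesssim h^{4\gamma}t^{4\sigma}.$$
So the slope term is estimated with $L^2$ error $O(h^{2\sigma}t^{2\sigma})$. If $\sigma=\gamma$, this is at most $b_n(\log n)^C$. If $\sigma=s$, it is $O(t^{4s})=O(a_n)$.

*Step 4: conclusion.* Add these estimators to the known number $\int_D\hat\jmath F(\hat v)$, and sum over $\chi$. By (6.4), the total error equals the centred average of $\varphi'(\kappa(Y_i))$ over the last $n_1$ observations, up to an $L^2$ error
$$\lesssim\varepsilon n^{-1/2}+a_n+b_n(\log n)^C.$$
Passing to the average over all $n$ observations costs $O((n\log n)^{-1/2})$. $\square$

### 6.2. Proof of Theorem 3.2

We construct two priors on uniform laws whose volumes are separated, but which no test can distinguish. Fine wrinkles create the difference in volume, and a coarse random field hides them. The main difficulty is that a uniform sample favours places where the manifold is stretched. We tune the wrinkles so that this carries no information.

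Notation is local to this subsection. Put
$$h:=(n\log n)^{-1/m},\qquad t:=n^{-1/(m+4\gamma)},\qquad\ell:=ht,\qquad\vartheta:=\ell^{2\gamma}/\log^2n.$$
The norms $|\cdot|_a$ refer to this $h$. We have
$$\vartheta\ge b_n(\log n)^{-C},\qquad h\le t,\qquad n^2\ell^m=t^{-4\gamma}/\log n.\tag{6.5}$$
Let $\mathbb S$ be the unit sphere in $\mathbb R^{m+1}$. For $g:\mathbb S\to\mathbb R$, the graph $\mathcal M_g\subset\mathbb R^{m+2}$ has volume element $J\,dx$, where $J:=(1+|\nabla g|^2)^{1/2}$. We take $g=g^{\rm c}+g^{\rm f}_u$, with the two terms defined next.

*The coarse field.* Let $\zeta$ be smooth, equal to $1$ on $[-1,1]^{m+1}$, and supported in $[-2,2]^{m+1}$. For $q\in h\mathbb Z^{m+1}$ put $P_q(z):=\sum_\alpha\xi_{q,\alpha}(z/4)^\alpha$. The sum is over all multi-indices, and the coefficients are independent standard normal variables. Set
$$g^{\rm c}(x):=\frac{h^\beta}{\log n}\sum_q(\zeta P_q)\Big(\frac{x-q}h\Big).$$

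*The wrinkles.* Let $R\ge0$ be a smooth radial covariance function on $\mathbb R^{m+1}$, supported in the unit ball, with $R(0)=1$. Write $D^2R(0)=-\lambda I$. Let $Z,Z'$ be centred stationary Gaussian fields with covariances $R(x)$ and $R(2x)$, independent of each other and of $g^{\rm c}$. For $u:\mathbb S\to[1/4,3/4]$ set
$$g^{\rm f}_u(x):=\frac{\ell^\beta}{\log n}\Big(\sqrt{1-u(x)}\,Z(x/\ell)+\sqrt{u(x)}\,Z'(x/\ell)\Big).$$
The variance of $g^{\rm f}_u(x)$ depends on neither $x$ nor $u$. Its gradient is therefore independent of its value. The gradient has covariance $\vartheta\Gamma_u$, where
$$\Gamma_u:=\lambda(1+3u)I+\frac{\ell^2\,\nabla u\nabla u^\top}{4u(1-u)}.$$

Fix a large integer $r_0$. Let $\mathcal G$ be the event that $|g^{\rm c}|_{r_0}\le h^\beta$ and that the derivatives of $Z,Z'$ of order at most $r_0$ are bounded by $\log n$ on $\ell^{-1}\mathbb S$. Gaussian tail bounds give $P(\mathcal G)\to1$.

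Put $Q(A,\Sigma):=\mathbb E(1+|A+\mathcal N(0,\Sigma)|^2)^{1/2}$.

**Lemma 6.1.** *There is a number $c_1=1+O(\vartheta)$ with the following property. If $|g^{\rm c}|_{r_0}\le h^\beta$, there is a function $\tau$, determined by $g^{\rm c}$, such that $|\tau|_\beta\lesssim h^{2\gamma}$ and, uniformly on $\mathbb S$,*
$$c_1Q(\nabla g^{\rm c},\vartheta\Gamma_{2/3+\tau})=Q(\nabla g^{\rm c},\vartheta\Gamma_{1/3})+O(1/n).$$
*If $\gamma\ge m/4$, one may take $\tau=0$.*

*Proof.* The function $Q$ is smooth up to $\Sigma=0$ and even in $A$, and $\partial_\Sigma\log Q(0,0)=I/2$. Hence
$$\Lambda(A,\Gamma):=\vartheta^{-1}\log\frac{Q(A,\vartheta\Gamma)}{Q(A,0)}=\tfrac12\operatorname{tr}\Gamma+A^\top M_1A+\vartheta M_0,$$
where $M_0,M_1$ are smooth functions of $(A,\Gamma)$ whose derivatives are bounded uniformly in $\vartheta$.

Put $c_1:=Q(0,\vartheta\Gamma_{1/3})/Q(0,\vartheta\Gamma_{2/3})$ and $A:=\nabla g^{\rm c}$. Exact equality in the lemma means that
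$$\Lambda(A,\Gamma_{2/3+\tau})-\Lambda(A,\Gamma_{1/3})=\Lambda(0,\Gamma_{2/3})-\Lambda(0,\Gamma_{1/3}).$$
The trace contributes the linear term $3m\lambda\tau/2$. Isolating it, we write the equation as $\tau=\mathcal F(\tau)$. Here $\mathcal F$ consists of a term in $\ell^2|\nabla\tau|^2$ and the terms containing $M_0$ or $M_1$.

Let $r\le r_0-1$. We have $|A|_r\lesssim h^\gamma$ and $\vartheta\le h^{2\gamma}$. So if $|\tau|_{r+1},|\tau'|_{r+1}\lesssim h^{2\gamma}$, then
$$|\mathcal F(\tau)|_r\lesssim h^{2\gamma},\qquad|\mathcal F(\tau)-\mathcal F(\tau')|_r\lesssim h^{2\gamma}|\tau-\tau'|_{r+1}.$$
The $k$th iterate of $\mathcal F$ from $0$ thus solves the equation up to $O(h^{2\gamma(k+1)})$. The resulting error in the lemma is $O(h^{2\gamma(k+2)})$, which is $O(1/n)$ once $2\gamma(k+2)\ge m$. Take the least such $k\ge0$, and take $r_0>k+\beta+2$. $\square$

If $|g^{\rm c}|_{r_0}>h^\beta$, set $\tau=0$. Prior $0$ uses $u=1/3$, and prior $1$ uses $u=2/3+\tau$. On $\mathcal G$ we have $\|g\|_{C^\beta}\lesssim1$ and $|\nabla g|\lesssim h^\gamma$, so the uniform law on $\mathcal M_g$ belongs to $\mathbb U_m$.

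*Separation.* On $\mathcal G$,
$$\operatorname{vol}(\mathcal M_g)=\operatorname{vol}(\mathbb S)+\tfrac12\int|\nabla g|^2+O(h^{4\gamma}).$$
Replacing $\tau$ by $0$ changes the integral by $O(h^{4\gamma})$. After this replacement, the integrand has range of dependence $O(h)$, so the integral has standard deviation $O(h^{2\gamma+m/2})$. Its means under the two priors differ by $m\lambda\vartheta\operatorname{vol}(\mathbb S)$. Both error terms are $o(\vartheta)$.

For a uniform law on a manifold of volume $V$ we have $T_\varphi=V\varphi(1/V)$, whose derivative in $V$ is $\psi(1/V)\ne0$. So under the two priors, $T_\varphi$ lies within $o(\vartheta)$ of two numbers at distance at least $c\vartheta$, with probability tending to one.

*A more informative experiment.* Put $c_0:=1$. Under prior $\theta\in\{0,1\}$, observe i.i.d. uniform points $X_1,\dots,X_{4n}$ of $\mathbb S$, the values $g(X_i)$, and conditionally independent Bernoulli marks with success probabilities $\min(1,c_\theta J(X_i)/2)$.

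On $\mathcal G$, the points $(X_i,g(X_i))$ with successful marks are i.i.d. uniform on $\mathcal M_g$. With probability tending to one, there are at least $n$ of them. So it suffices to show that the two laws of this experiment are at total variation distance $o(1)$.

Condition on the $X_i$. Call a pair *close* if its distance is at most $\ell$. Assign each close pair to the lattice point $q$ nearest its first member, and call such $q$ *active*. Call $X_i$ *exposed* if it lies in $q+h[-2,2]^{m+1}$ for some active $q$. Members of close pairs are exposed. Since $nh^m\le1$, the expected number of exposed points is $O(n^2\ell^m)$.

We modify the experiment three times, each time at cost $o(1)$ in total variation. We use the fact that changing independent success probabilities near $1/2$ by amounts $\Delta_i$ costs $O((\sum\Delta_i^2)^{1/2})$.

(a) Replace the marks of exposed points by fair coins. On $\mathcal G$ each $\Delta_i$ is $O(h^{2\gamma})$, and $h^{4\gamma}n^2\ell^m\to0$ by (6.5).

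(b) Given $g^{\rm c}$, the gradients of $g^{\rm f}_u$ at unexposed points are independent of each other and of all the observed values. By Lemma 6.1, given $g^{\rm c}$ and the values, the marks of these points are independent with success probabilities
$$Q(\nabla g^{\rm c}(X_i),\vartheta\Gamma_{1/3})/2+O(1/n)$$
under both priors. The truncation at $1$ has an exponentially small effect. Drop the error term. The marks are now generated by a common rule from the $P_q$ with $q$ inactive.

(c) Under prior $1$, replace $\tau$ by $0$ in the values. This is needed only if $\gamma<m/4$. In that case $n^3\ell^{2m}\to0$, so the close pairs are disjoint with probability tending to one. Given $g^{\rm c}$, only the correlations within close pairs change.

For a pair with $X_i-X_k=\ell\delta$, the correlation when $\tau=0$ lies in $[0,1-c|\delta|^2]$. Since $|\tau|_1\lesssim h^{2\gamma}$, including $\tau$ changes it by $O(h^{2\gamma}|\delta|^2)$. The relative entropy is therefore $O(h^{4\gamma})$ per pair, and the total tends to zero as in (a).

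*The Gaussian comparison.* Reveal the inactive $P_q$. The marks then carry no further information. Subtract the revealed part from the values and divide by $h^\beta/\log n$. What remains is a centred Gaussian vector with covariance $\Sigma_\theta\ge UU^\top$, where $U$ maps the active coefficients $\xi_{q,\alpha}$ to the values. The matrix $\Sigma_0$ is a.s. invertible.

For a close pair $i,k$ assigned to $q$, write $z_l:=(X_l-q)/h$. With $\mathbf e_i$ the coordinate vectors,
$$\Sigma_1-\Sigma_0=\sum_{\text{close }i,k}d_{ik}\big(\mathbf e_i\mathbf e_k^\top+\mathbf e_k\mathbf e_i^\top\big),\qquad|d_{ik}|\lesssim t^{2\gamma}|z_i-z_k|^2.$$
Indeed $d_{ik}=t^{2\beta}(R(2\delta)-R(\delta))/3$, where $\delta=(z_i-z_k)/t$.

Let $I_q$ index the points in $q+h[-2,2]^{m+1}$. The polynomial
$$\prod_{l\in I_q\setminus\{i\}}\frac{\langle z-z_l,\,z_i-z_l\rangle}{|z_i-z_l|^2}$$
equals $1$ at $z_i$ and vanishes at the other $z_l$. Also $\zeta(z_i)=1$. Its coefficient vector $\mathbf b_i$ in the basis $(z/4)^\alpha$, placed in block $q$, therefore satisfies $U\mathbf b_i=\mathbf e_i$. The $\ell^1$ norm of coefficients is submultiplicative, so
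$$|\mathbf b_i|\le\prod_{l\in I_q\setminus\{i\}}C|z_i-z_l|^{-1}.$$
The same holds for $k$.

Now $\|\Sigma_0^{-1/2}U\|\le1$, and different blocks $q$ are orthogonal. Hence the Frobenius norm $\Delta:=\|\Sigma_0^{-1/2}(\Sigma_1-\Sigma_0)\Sigma_0^{-1/2}\|_F$ satisfies
$$\Delta^2\le\sum_q\Big(\sum_{i,k\text{ assigned to }q}2|d_{ik}||\mathbf b_i||\mathbf b_k|\Big)^2\lesssim t^{4\gamma}\sum_{\text{close }i,k}\ \prod_{l\in I_q\setminus\{i,k\}}\frac C{|z_i-z_l|^2|z_k-z_l|^2}.$$
The factor $|I_q|^2$ from the Cauchy–Schwarz inequality has been absorbed into the product.

Fix $X_i$ and $X_k$. Since $m\ge4$, each other point contributes a factor with mean at most $1+Ch^m\log(C/|z_i-z_k|)$. The product therefore has mean at most $(C/|z_i-z_k|)^{C/\log n}$. The average of this quantity over $|z_i-z_k|\le t$ is bounded. By (6.5),
$$\mathbb E\Delta^2\lesssim t^{4\gamma}n^2\ell^m\to0.$$
By Pinsker's inequality, the two Gaussian laws are at total variation distance $O(\Delta)$.

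Thus no test distinguishes the priors. Every estimator errs by at least $c\vartheta$ with probability bounded below, for some law in $\mathbb U_m$. $\square$

## 7. Proofs of Theorems 2.1–2.4

### 7.1. Proofs of Theorems 2.1 and 2.2

Take $\varphi(x)=-x\log x$ or $\varphi(x)=x^\rho$. Neither $\varphi''$ nor $\psi$ has a zero. Theorem 3.1 gives the upper bound in Theorem 2.1. Theorem 3.2 gives the lower bound involving $b_n$ when $m\ge4$. When $m\le3$, we have $b_n\le n^{-1/2}$.

The other two lower bounds are classical [7], and we recall them on $\mathbb S$. Put $\kappa_0:=1/\operatorname{vol}(\mathbb S)$. Along the family $\kappa_0(1+\theta x_1)$, the derivative of $T$ at $\theta=1/2$ is nonzero, because $\varphi'$ is strictly monotone. Comparing $\theta=1/2$ with $\theta=1/2+cn^{-1/2}$ gives the bound $cn^{-1/2}$.

Next let $\ell:=n^{-2/(m+4s)}$. Take $\asymp\ell^{-m}$ disjoint congruent bumps $\omega_i$ of width $\ell$, height $1$ and integral zero. Compare $\kappa_0$ with $\kappa_0(1+c\ell^s\sum_i\epsilon_i\omega_i)$, where the $\epsilon_i$ are independent random signs. Since $\varphi''(\kappa_0)\ne0$, the functional changes by an amount $\asymp c^2\ell^{2s}=c^2a_n$. If $\epsilon'$ is an independent copy of $\epsilon$, the likelihood ratio has second moment
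$$\mathbb E\Big(1+c^2\ell^{2s}\kappa_0\|\omega_1\|_2^2\sum_i\epsilon_i\epsilon_i'\Big)^n\le\exp\big(Cc^4n^2\ell^{m+4s}\big)=e^{Cc^4}.$$
Taking $c$ small completes the proof of Theorem 2.1.

The exponent of $a_n$ exceeds $1/2$ exactly when $s>m/4$. The exponent of $b_n$ exceeds $1/2$ exactly when $16\gamma^2+4m\gamma-m^2>0$, that is, when $\gamma>(\sqrt5-1)m/8$.

Under (2.1), the remainder in Theorem 3.1 is therefore $o(n^{-1/2})$, and the classical central limit theorem applies. The converse follows from Theorem 2.1. Finally, sum the kernels (6.4) over $\chi$. Their sample variance estimates $\varsigma^2$ consistently. $\square$

### 7.2. Proof of Theorem 2.3

*Upper bound.* Use the notation of Sections 4 and 5, with $\kappa=1/V$. We may take $s=\beta$, so that $\sigma=\gamma$. For each $\chi$, define the known function $u_\chi:=\chi(X(\xi))\,\hat\jmath/j$ on its tube. On $\mathcal M$ we have $u_\chi=\chi+O(h^\beta)$. Put
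$$V_0:=\sum_\chi\int\chi(X)\,\hat\jmath\,d\xi,\qquad B:=\mathbb E\sum_\chi u_\chi(Y),\qquad\Gamma:=\sum_\chi\int u_\chi\,p\,f\,e\,d\xi.$$
The number $V_0$ is known. Since $p=jW/V$ and $Vf=W=1+O(h^{2\gamma})$,
$$V_0=V\sum_\chi\int u_\chi\,p\,W^{-1}d\xi=VB-V^2\Gamma+O(h^{4\gamma}).$$

As $\sum_\chi u_\chi=1+O(h^\beta)$, the sample mean $\hat B$ has $L^2$ error $O(h^\beta n^{-1/2})$. Let $\hat\Gamma$ be the $U$-statistic of $\sum_\chi u_\chi(y)\Theta_r(y,y')$, with $r=n^{-1/m-1/(m+4\gamma)}$. By Lemmas 5.1 and 5.3, its $L^2$ error is at most $b_n(\log n)^C$. Since $\Gamma=O(h^{2\gamma})$, the estimator
$$\hat V:=\frac{V_0+(V_0/\hat B)^2\,\hat\Gamma}{\hat B}$$
satisfies $|\hat V-V|\lesssim|\hat B-B|+|\hat\Gamma-\Gamma|+h^{4\gamma}$. This proves the upper bound.

*Lower bound.* For $m\ge4$, Theorem 3.2 with $\varphi\equiv1$ gives the term $b_n$. If $m\le3$ and $\beta\ge5/2$, then $b_n\le n^{-1/2-\beta/m}$. It remains to prove the bound $cn^{-1/2-\beta/m}$.

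Let $\ell:=n^{-1/m}$. Take $\asymp n$ disjoint congruent bumps $\omega_i\ge0$ on $\mathbb S$, of width $\ell$ and height $1$. Let $g:=\ell^\beta\sum_i\epsilon_i\omega_i$, with independent random signs. The manifold $\{(1+g(x))x:x\in\mathbb S\}$ has volume element
$$J=(1+g)^{m-1}\big((1+g)^2+|\nabla g|^2\big)^{1/2}.$$
Flipping one sign changes the volume by an amount $\asymp\ell^{\beta+m}$, whatever the other signs are.

As in Section 6.2, a uniform sample can be simulated from $4n$ uniform points of $\mathbb S$, their values of $g$, and marks with success probability $J/2$. The simulation fails with exponentially small probability. On average, a positive fraction of the bumps contain none of these points, and their signs are independent of the data. The expected conditional variance of the volume is therefore at least $cn\ell^{2\beta+2m}=cn^{-1-2\beta/m}$. $\square$

### 7.3. Proof of Theorem 2.4

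Put $\varepsilon:=n^{-\beta/m}$.

*Upper bound.* Choose dimension $m$ if the sample belongs to the closure of the set of $n$-tuples that lie on some member of $\mathbb M_m$. This rule never errs under $\mathbb P_m$.

Let $P\in\mathbb P_{m'}$. The members of $\mathbb M_m$ near its support are finite unions of $C^\beta$ graphs. By the Kolmogorov–Tikhomirov bound [13], they have a Hausdorff $\varepsilon$-net of size $\exp(C\varepsilon^{-m/\beta})=e^{Cn}$. The $2\varepsilon$-neighbourhood of each is covered by $O(\varepsilon^{-m})$ balls of radius $3\varepsilon$, so it has probability $O(\varepsilon^{m'-m})$. The probability of error is at most $(C\varepsilon^{m'-m})^n$.

*Lower bound.* Let $P'$ be uniform on a smooth $m'$-manifold containing $[0,1]^{m'}$. Take a smooth $m$-manifold containing $[-1,2]^m\times\{0\}$. Divide $[0,1]^m$ into between $2n$ and $Cn$ equal cubes, and call the concentric cube of half the side the *core*.

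Using smooth bumps, lift each core to a height chosen independently and uniformly in $[0,\varepsilon]^{m'-m}$. The resulting manifold is in $\mathbb M_m$. Let $\bar P$ be the mixture of the $n$-fold products of the uniform laws on these manifolds.

Let $E$ be the event that the $n$ points lie above distinct cores, at heights in $[0,\varepsilon]^{m'-m}$. On $E$, the measure $\bar P$ has Lebesgue density at least $(c\varepsilon^{m-m'})^n$, which exceeds the density of $P'^{\otimes n}$. The two error probabilities of any test therefore add up to at least
$$P'^{\otimes n}(E)\ge(c\varepsilon^{m'-m})^n.\qquad\square$$
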